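# Fluctuations of Ergodic Averages along Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For measure-preserving actions of $\mathbb Z^d$, the probability that the ergodic averages cross a given gap $K$ times decays exponentially in $K$, uniformly over all actions. This theorem of Kalikow and Weiss was extended to groups of polynomial growth by Moriakov. We prove exponential decay for Bourgain's averages
$$\frac1N\sum_{n\le N}f\big(T_1^{P_1(n)}\cdots T_l^{P_l(n)}x\big)$$
of functions $0\le f\le1$. The constants depend only on the gap and on the degrees of the polynomials, and no faster decay is possible. The main tools are a sampling theorem for bounded functions and a density increment argument based on Weil's bound.

## 1. Introduction

Let $\alpha<\beta$. We write $\mathcal F^K_{(\alpha,\beta)}$ for the set of real sequences with **at least $K$ fluctuations** across $(\alpha,\beta)$. These are the sequences having terms $a_{i_0},\dots,a_{i_K}$, $i_0<\dots<i_K$, that lie alternately above $\beta$ and below $\alpha$. For $\lambda>0$, the **jump count** $J_\lambda(a)$ is the supremum of the $K$ for which there are **successive pairs** $i_1<i_1'\le i_2<i_2'\le\dots\le i_K<i_K'$ with all $|a_{i_j'}-a_{i_j}|\ge\lambda$. Every sequence in $\mathcal F^K_{(\alpha,\beta)}$ has $J_{\beta-\alpha}\ge K$.

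Our main result is the following.

**Theorem.** *Let $d\ge1$ and $0<\alpha<\beta<1$. There are constants $c_1=c_1(d,\beta-\alpha)$ and $c=c(d)>0$ with the following property. Let $T_1,\dots,T_l$ be commuting invertible measure-preserving transformations of a probability space $(X,\mathcal B,\mu)$, let $P_1,\dots,P_l\in\mathbb Z[n]$ have degree at most $d$, and let $f:X\to[0,1]$ be measurable. Then for all $K\ge1$*
$$\mu\Big(\Big\{x:\big(\mathbb E_{n\le N}f(T_1^{P_1(n)}\cdots T_l^{P_l(n)}x)\big)_{N\ge1}\in\mathcal F^K_{(\alpha,\beta)}\Big\}\Big)\le c_1e^{-c(\beta-\alpha)^2K}.$$

Exponential decay is known for intervals [Iv], cubes [KW], balls in groups of polynomial growth [Mo, HL], and suitable Følner sequences in amenable groups [Ga]. These averaging sets are almost invariant, which polynomial orbits are not.

Bourgain [Bo] proved that polynomial averages converge almost everywhere. The best earlier fluctuation bound that we know comes from the jump inequalities of Mirek, Stein and Zorin-Kranich [MSZ2], which rest on the Ionescu–Wainger theorem [IW]. It is $C_pK^{-p/2}$ for each $p<\infty$. To our knowledge the theorem is new already for $\mathbb E_{n\le N}f(T^{n^2}x)$. Pointwise convergence is now also known for nilpotent actions [IMMS, So], but we treat only commuting transformations.

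As in [KMT], we model the averages by functions of a real variable and an arithmetic variable. Exponential decay is easy when these two variables are independent. At scales $N\approx e^{K}$ they are independent only as far as moduli $e^{O(K)}$ can detect, while the event to be estimated has probability $e^{-cK}$. We show that, on a suitable progression, such an event is seen by the polynomial only through moduli $\exp(K^{\varepsilon})$. For these smaller moduli we can pass to independent variables and back.

Section 2.1 recalls the circle method, and Section 2.2 treats the real variable and transference. The two main tools are developed in Sections 2.3 and 2.4. In Section 3 we prove Theorem 3.1, which is the stronger version of the theorem for jump counts.

## 2. Preliminaries

Fix $d\ge1$ and $\lambda\in(0,1]$. Constants depending only on $d$ are called **universal**. The letters $c,C$ and the symbols $\lesssim$, $O(\cdot)$ refer to universal constants, while $\lesssim_\lambda$ and the word *large* allow dependence on $\lambda$ too.

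### 2.1. Polynomial Averages and Exponential Sums

Put $[R]=\{1,\dots,R\}$, $e(t)=e^{2\pi it}$ and $\gamma(t)=(t,t^2,\dots,t^d)$. Let $m=\lceil8/\lambda\rceil$ and $N_k=2^{k/m}$ for $k\ge0$. For $f$ on $\mathbb Z^d$ set
$$A_kf(x)=\mathbb E_{1\le n\le N_k}f(x+\gamma(n)).$$
For periodic functions and sets, means, densities and $\|\cdot\|_2$ are normalized over a period.

The order of $\xi\in(\mathbb Q/\mathbb Z)^d$ is its **denominator** $\operatorname{den}\xi$. Let $Z\ge0$ be a trigonometric polynomial with denominators at most $Q$. It has at most $Q^{d+1}$ coefficients, each bounded by $\widehat Z(0)$. Summing geometric series gives
$$\mathbb E_{x\in I}Z(x)\le2\widehat Z(0)\quad\text{for every box $I$ with sides at least }Q^{d+2}.\tag{2.1}$$

For $q\ge1$ and $b\in[q]$, let $G_{q,b}(\zeta)$ be the mean over $n$ of $e\big(\zeta\cdot(\gamma(b+qn)-\gamma(b))/q\big)$. Let $G(\zeta)$ be the mean of $e(\zeta\cdot\gamma(n))$.

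**Lemma 2.1.** *We have $\mathbb E_{b\in[q]}|G_{q,b}(\zeta)|^2\le\Gamma(\operatorname{den}\zeta)$, where $\Gamma(r)=\prod_{p^i\|r}Cp^{-\lceil i/(3d)\rceil}$. In particular, $|G(\zeta)|\lesssim(\operatorname{den}\zeta)^{-c}$.*

*Proof.* Let $p^i\|\operatorname{den}\zeta$ with $i\ge1$, and let $p^j\|q$. By the Chinese remainder theorem it suffices to bound the mean square of
$$\mathbb E\big[e(P(n)/p^{i+j})\,\big|\,n\bmod p^j\big],$$
where $P$ has degree at most $d$, no constant term, and a coefficient prime to $p$. If $i+j=1$, Weil's bound gives $d^2/p$.

Otherwise put $s=\min(i,\lfloor(i+j)/2\rfloor)\ge i/3$. Condition further on $n\bmod p^{i+j-s}$. By Taylor's formula the conditional expectation vanishes unless $p^s\mid P'(n)$. A primitive polynomial of degree at most $d$ is divisible by $p^s$ on at most $d$ classes modulo $p^{\lceil s/d\rceil}$, as one sees by factoring it over $\overline{\mathbb Q}_p$. The $p$-part of the content of $P'$ is at most $d$. So the probability that $p^s\mid P'(n)$ is $O(p^{-\lceil s/d\rceil})$. ∎

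It will matter that each prime contributes a full factor $1/p$.

For $F$ on $\mathbb R^d$ let $\mathcal V_kF(u)=\int_0^1F(u+\gamma(N_kt))\,dt$. With $\tau_k(\theta)=\max_iN_k^i|\theta_i|$, its multiplier $v_k$ satisfies, by van der Corput's lemma,
$$|1-v_k|\lesssim\tau_k,\qquad|v_k|\lesssim\tau_k^{-1/d}.\tag{2.2}$$
For $F$ on $\mathbb Z^d$, extend $F$ as a step function and let $V_kF(u)$ be the mean of $\mathcal V_kF$ over $u+[0,1)^d$. Thus $V_k$ is convolution with a probability measure. By Poisson summation its multiplier at $\theta\in[-\frac12,\frac12)^d$ is
$$\sum_{j\in\mathbb Z^d}v_k(\theta+j)\prod_i\Big(\frac{\sin\pi\theta_i}{\pi(\theta_i+j_i)}\Big)^2=v_k(\theta)+O(N_k^{-1/d}).\tag{2.3}$$
Differences of frequencies will always be represented in this cube.

The **lift** of $f$, with a finite set of frequencies $\Xi\subset(\mathbb Q/\mathbb Z)^d$ and window $\varrho$, is
$$F(u,v)=\sum_{\xi\in\Xi}e(\xi\cdot v)\,\mathbb E_{y\in u+[\varrho]^d}f(y)e(-\xi\cdot y)\qquad(u,v\in\mathbb Z^d).$$
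We let $V_k$ act on $u$. On $v$ we act by the operator $S$, where $SU(v)$ is the mean of $U(v+\gamma(n))$ over a full period in $n$. The next lemma is a form of Bourgain's $L^2$ estimate [Bo].

**Lemma 2.2.** *There is a universal $\delta\in(0,1)$ with the following property. Let $2\le H\le R$, $\varrho\le R$ and $z\in[R]^d$. Suppose that $\Xi$ contains every frequency of denominator at most $H$ and none of denominator greater than $R$. Then, for $f$ periodic or in $\ell^2$,*
$$\Big\|\sup_{k:\,N_k\ge R^{1/\delta}}|A_kf(x)-SV_kF(x-z,x)|\Big\|_2\lesssim_\lambda H^{-\delta}\|f\|_2 .$$

*Proof.* Fix a small universal $\delta_0$, take $\delta\le\delta_0/3$, and let $2^{s(k)}$ be the largest power of two not exceeding $N_k^{\delta_0}$. The shift and the window contribute factors $1+O(\min(1,R|\theta-\xi|))$. So by (2.2) and (2.3) the second operator has multiplier $\sum_{\xi\in\Xi}G(\xi)v_k(\theta-\xi)+O(N_k^{-c})$.

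The multiplier of $A_k$ is the same sum over $\operatorname{den}\xi<2^{s(k)}$, up to $O(N_k^{-c})$. Indeed, the terms with $\tau_k(\theta-\xi)>N_k^{1/2}$ are negligible by (2.2), and there is at most one other term. If there is one, split $n$ into classes modulo $\operatorname{den}\xi$ and compare sums with integrals. If there is none, the multiplier is $O(N_k^{-c})$ by Weyl's inequality [GT, Proposition 4.3].

Up to summable errors $O(N_k^{-c})$, the difference is therefore the sum over $s<s(k)$ with $2^{s+1}>H$ of
$$\mu_{k,s}(\theta)=\sum_{\xi\notin\Xi,\ 2^s\le\operatorname{den}\xi<2^{s+1}}G(\xi)v_k(\theta-\xi)\mathbf 1_{|\theta-\xi|_\infty<4^{-s-2}}.$$
The terms have disjoint supports, so $|\mu_{k,s}|+\sum_k|\mu_{k+1,s}-\mu_{k,s}|\lesssim_\lambda2^{-cs}$. By the Rademacher–Menshov inequality, the maximal operator over $k\le m4^{s+2}$ has norm $\lesssim_\lambda(s+1)2^{-cs}$.

For larger $k$ put $Q=4^{s+2}\operatorname{lcm}(1,\dots,2^{s+1})\le N_k^{1/2}$. Let $\pi_k$ be the multiplier of the average over $Q\mathbb Z^d\cap\prod_i[0,N_k^i)$, and let $\mu_s=\sum_\xi G(\xi)\mathbf 1_{|\theta-\xi|_\infty<1/(2Q)}$, over the same $\xi$. By (2.2), $\sum_k|\mu_{k,s}-\pi_k\mu_s|^2\lesssim_\lambda2^{-2cs}$. The strong maximal theorem now bounds this part by a $\lambda$-dependent multiple of $2^{-cs}$. Sum over $s$ and decrease $\delta$. ∎

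### 2.2. Averages along the Real Curve and a Transference Principle

We need a convex substitute for the jump count:
$$\Psi_\varepsilon(a)=\sup\sum_j\big(|a_{i_j'}-a_{i_j}|-\varepsilon\big)_+,$$
the supremum being over families of successive pairs. It is superadditive over disjoint intervals of indices, and $\Psi_\varepsilon\le\sum_{i\ge0}2^{i+1}\varepsilon J_{2^i\varepsilon}$.

The jump inequality for the real curve [JSW, MSZ1] states that $\int J_\varepsilon(\mathcal V_\bullet F)\lesssim\varepsilon^{-2}\|F\|_2^2$. It holds for the full family of dilations, so the constant does not depend on $m$. Hence
$$\int\Psi_\varepsilon(\mathcal V_\bullet F)\lesssim\varepsilon^{-1}\|F\|_2^2.\tag{2.4}$$

**Lemma 2.3.** *If $F:\mathbb Z^d\to[0,1]$ is periodic and $0<\varepsilon\le\lambda$, then $\exp(c\varepsilon\Psi_\varepsilon(V_\bullet F))$ has mean $O(1)$.*

*Proof.* For $j\in\mathbb Z$ let $E_j$ be the conditional expectation on the grid of boxes in $\mathbb R^d$ with sides $2^j,2^{2j},\dots,2^{dj}$. Call $j(k)=\lceil k/m\rceil$ the generation of $k$. By convexity it suffices to treat $\mathcal V_kF$ on one box of level $j_0$, for $j(k)\le j_0$, uniformly in $j_0$. Within one generation, $\mathcal V_kF(u)$ has total variation at most $1$.

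The quantity $\|g-E_jg\|_2^2$ is at most a constant times the mean of $\|g-g(\cdot+y)\|_2^2$ over $|y_i|\le2^{ij}$. Apply Plancherel's theorem and (2.2) after restricting $F$ to a neighbourhood of a box. This gives, for $l\ge0$,
$$E_j\sum_{j(k)\le j}|\mathcal V_kF-E_{j(k)-l}\mathcal V_kF|^2\lesssim m2^{-l/d}.\tag{2.5}$$
Put $l_0=\lceil C\log(2/\varepsilon)\rceil$ with $C$ big enough, and $g_k=E_{j(k)-l_0}\mathcal V_kF$. Let $\mathcal N(u)$ count the *bad* generations, namely those containing a $k$ with $|\mathcal V_kF-g_k|>\varepsilon/4$. Then
$$\Psi_\varepsilon(\mathcal V_\bullet F)\le\Psi_{\varepsilon/2}(g)+3\mathcal N .$$

If $j$ is bad, then almost surely, for some $l>l_0$, we are in the event $B_{j,l}$ that
$$|(E_{j-l}-E_{j-l+1})\mathcal V_kF|>\varepsilon/(8l^2)\quad\text{for some $k$ of generation $j$}.$$
This event is measurable at level $j-l$, and (2.5) gives $E_j\sum_{j'\le j}\mathbf 1_{B_{j',l}}\le2^{-l/(2d)}$. Choosing bad generations greedily from the top gives a chain of events $B_{j_i,l_i}$ with $j_{i+1}\le j_i-l_i$ and $\mathcal N\le\sum l_i$. Summing over all chains by successive conditioning, we obtain
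$$\mathbb E\,2^{\mathcal N/(4d)}\le\sum_{n\ge0}\Big(\sum_{l>l_0}2^{-l/(4d)}\Big)^n\le2 .$$

Next, $E_{j(k)-l_0}\Psi_{\varepsilon/2}((g_{k'})_{k'\le k})\le C/\varepsilon$. Here the top $l_0$ generations contribute $O(l_0)$. The others are controlled by the localized form of (2.4) and by (2.5), since
$$\Psi_{\varepsilon/2}(g)\le\Psi_{\varepsilon/4}(\mathcal V_\bullet F)+16\varepsilon^{-1}\sum_k|\mathcal V_kF-g_k|^2 .$$
Read the indices downwards, and stop when $\Psi_{\varepsilon/2}$ of the terms read so far exceeds $t$. Stopping at $k$ is measurable at level $j(k)-l_0$. Hence
$$\mathbb P\big(\Psi_{\varepsilon/2}(g)>t+2+2C/\varepsilon\big)\le\tfrac12\,\mathbb P\big(\Psi_{\varepsilon/2}(g)>t\big).$$
The two tail bounds prove the lemma. ∎

**Lemma 2.4 (Transference principle).** *Suppose that for every periodic $f:\mathbb Z^d\to[0,1]$ the set where $J_\lambda((\mathbb E_{n\le N}f(x+\gamma(n)))_N)\ge K$ has density at most $t$. Then the corresponding set for the averages in the main theorem has measure at most $t$.*

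*Proof.* Absorb the constant terms of the $P_i$ into $f$. The averages become $\mathbb E_{n\le N}f(\gamma(n)\cdot x)$ for an action of $\mathbb Z^d$. We follow Calderón's argument. Restrict to $N\le N'$, and apply the hypothesis to the periodic extension of $y\mapsto f(y\cdot x)$ from $[T]^d$. Integrate in $x$, let $T\to\infty$, and then let $N'\to\infty$. ∎

### 2.3. Sampling Theorem

Let $Y$ be a large integer and $\Omega=(\mathbb Z/Q\mathbb Z)^d$, where $Q$ is the least common multiple of the integers up to $e^Y$. With its uniform measure, $\Omega$ is a product space with one coordinate for each prime $p\le e^Y$.

The **degree** of a character $\xi$ of $\Omega$ is the number of primes dividing $\operatorname{den}\xi$, so $\operatorname{den}\xi\le e^{Y\deg\xi}$. Every frequency of denominator at most $e^Y$ is a character of degree at most $2Y$.

Call a probability measure $\nu$ on $\Omega$ **admissible** if $\int Z\,d\nu\le2\widehat Z(0)$ for every $Z\ge0$ of degree at most $3Y^9$. The uniform measure is admissible. By (2.1), so is the image of the uniform measure on any cube of side at least $\exp(Y^{11})$.

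**Theorem 2.5 (Sampling).** *There are real numbers $W(\xi)$, bounded by $e^5$, equal to $1$ for $\deg\xi\le2Y$ and to $0$ for $\deg\xi>Y^9$, with the following property. Let $\nu,\nu'$ be admissible and $\varphi:\Omega\to[-1,1]$. Then the real function*
$$W_\nu\varphi(z)=\sum_\xi W(\xi)\,\widehat{\varphi\nu}(\xi)\,e(\xi\cdot z)$$
*satisfies $\|(|W_\nu\varphi|-C_0)_+\|_{L^2(\nu')}\le e^{-Y}$, where $C_0=20e^5$.*

*Proof.* Fix $0\le\rho\le1-Y^{-2}$. For $z\in\Omega$, let $\mu_z$ be the product measure that keeps each coordinate of $z$ with probability $\rho$ and resamples it otherwise. The noise operator $T_\rho g(z)=\int g\,d\mu_z$ has multiplier $\rho^{\deg\xi}$. Write $\|g\|_{(s)}^2=\sum_\xi s^{\deg\xi}|\widehat g(\xi)|^2$.

**Claim 1.** *Let $\sigma_j=1/((j+1)Y^2)$. For real $g,\psi$ of degree at most $\frac32Y^9$,*
$$\int|T_\rho(g\psi)|\,d\nu\le2\,\|g\|_{(1+\sigma_j)}\,\|\psi\|_{(1/(1+\sigma_{j+1}))}.$$

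Let $g=\sum_Ig^{I,z}$ be the Hoeffding decomposition of $g$ with respect to $\mu_z$, and put
$$\mathcal Q_tg(z)=\sum_It^{|I|}\|g^{I,z}\|^2_{L^2(\mu_z)}.$$
By Cauchy–Schwarz, $|T_\rho(g\psi)|^2\le\mathcal Q_tg\cdot\mathcal Q_{1/t}\psi$.

The form $\mathcal Q_t$ is the tensor product of the one-coordinate forms $(\text{mean})^2+t\cdot\text{variance}$. On constants these forms do not depend on $z$, so $\deg\mathcal Q_tg\le2\deg g$. Averaged over $z$, a one-coordinate form becomes $(\text{mean})^2+(\rho^2+t(1-\rho^2))\cdot\text{variance}$ for the uniform measure. Admissibility therefore gives
$$\int\mathcal Q_tg\,d\nu\le2\|g\|^2_{(\rho^2+t(1-\rho^2))}.$$
Choose $t$ with $\rho^2+t(1-\rho^2)=1+\sigma_j$. Then $\rho^2+(1-\rho^2)/t=1/(1+\sigma)$, where
$$\frac1\sigma=\frac1{\sigma_j}+\frac{\rho^2}{1-\rho^2}\le\frac1{\sigma_{j+1}}.$$
This proves Claim 1.

**Claim 2.** *The function $h_\rho(z)=\sum_{\deg\xi\le Y^9}\rho^{\deg\xi}\widehat{\varphi\nu}(\xi)e(\xi\cdot z)$ satisfies $\|h_\rho\mathbf 1_{|h_\rho|>20}\|_{L^2(\nu')}\le e^{-2Y}$.*

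Write $h=h_\rho$. We construct approximate powers $g_0=1,g_1,\dots,g_Y$ of $h$, each of degree at most $Y^5$. Given $g_j$, define $\tilde g$ of degree at most $Y^9+Y^5$ by
$$\langle\tilde g,\psi\rangle=\int\varphi\,T_\rho(g_j\psi)\,d\nu\qquad(\deg\psi\le Y^9+Y^5).$$
Let $g_{j+1}$ be the part of $\tilde g$ of degree at most $Y^5$. By Claim 1 and induction, $\|\tilde g\|_{(1+\sigma_{j+1})}\le2^{j+1}$. Hence
$$\|\tilde g-g_{j+1}\|_2\le2^{j+1}(1+\sigma_{j+1})^{-Y^5/2}\le2^Ye^{-Y^2/5}.$$

The number $\langle hg_j,\psi\rangle$ is given by the same integral, with $g_j\psi$ replaced by its part of degree at most $Y^9$. By admissibility,
$$\|\tilde g-hg_j\|_2\le\sqrt2\,\rho^{Y^9}\|g_j\|_\infty\le2^{Y+1}e^{-Y^7+(d+1)Y^6}.$$
So $r_j=hg_j-g_{j+1}$ has $\|r_j\|_2\le e^{-Y^2/6}$. Where $|h|>20$, telescoping gives
$$h=h^{1-Y}g_Y+\sum_{j<Y}h^{-j}r_j .$$
By the admissibility of $\nu'$, the norm in Claim 2 is at most $\sqrt2\,(20^{1-Y}2^Y+Ye^{-Y^2/6})\le e^{-2Y}$.

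It remains to remove the noise, which we do by Chebyshev extrapolation. Interpolate polynomials of degree $2Y$ at the extremal points $\rho_i$ of the Chebyshev polynomial of $[0,1-Y^{-2}]$, and evaluate at $1$. This gives numbers $a_i$ with $\sum_ia_i\rho_i^j=1$ for $0\le j\le2Y$. The sum $\sum|a_i|$ is the value of that Chebyshev polynomial at $1$, which is at most $\exp(4Y/\sqrt{Y^2-1})\le e^5$. Take $W_\nu\varphi=\sum_ia_ih_{\rho_i}$. ∎

### 2.4. Spread Measures

We begin with a version of global hypercontractivity [KLLM]. On a finite product probability space let $L_I=\prod_{i\in I}(1-\mathbb E_i)$, where $\mathbb E_i$ integrates out coordinate $i$.

**Lemma 2.6.** *If $U$ has degree at most $k$ and $r\ge2$ is even, then*
$$\|U\|_r\le(4r)^k\max_{I,\,x_I}\|L_IU(x_I,\cdot)\|_2 .$$

*Proof.* Let $\rho=1/(2r)$. For a vector $a$ and a mean-zero random vector $Z$ in a Hilbert space, Taylor's formula gives
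$$\mathbb E|a+\rho Z|^r\le|a|^r+\tfrac18\mathbb E\big[|Z|^2(|a|+\rho|Z|)^{r-2}\big]\le(|a|^2+\mathbb E|Z|^2)^{r/2}+\mathbb E|Z|^r .$$
Induction on the number of coordinates, for Hilbert-valued functions, yields
$$\|T_\rho U\|_r^r\le\sum_I\mathbb E_{x_I}\|L_IU(x_I,\cdot)\|_2^r .$$
Apply this to $T_\rho^{-1}U$. By orthogonality, each norm on the right grows by at most $(2r)^k$. Finally, $\sum_I\|L_IU\|_2^2\le2^k\|U\|_2^2$. ∎

Put $\kappa=1/(40d)$ and $\eta=10^{-5}d^{-2}$. The claim in the next proof is a crude relative of the arithmetic level-$d$ inequality of Green and Sawhney [GS].

**Lemma 2.7.** *Let $L$ be large, $H\ge e^{5L/\kappa}$, and let $I\subset\mathbb Z^d$ be a box with sides at least $H^{5(d+2)}$. Let $w:I\to\mathbb R$, and put $w_{D,a}=D^d\mathbf 1_{a+D\mathbb Z^d}\,w$. Suppose that $|w|\le e^{3L}$ and that $\mathbb E_I|w_{D,a}|\le D^\eta$ for all $a$ and all $D\le2H$. Then $\widehat w(\zeta)=\mathbb E_{x\in I}w(x)e(-\zeta\cdot x)$ satisfies*
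$$\sum_{\operatorname{den}\zeta\le H}\Gamma(\operatorname{den}\zeta)\,(\operatorname{den}\zeta)^\eta\,|\widehat w(\zeta)|^2\le\exp(L^{1/100}).$$

*Proof.* Let $P_0=L^{1/\kappa}$. Call an integer *smooth* if all its prime factors are at most $P_0$, and *rough* if they all exceed $P_0$.

**Claim.** *If $DQ\le2H$, the sum of $|\widehat{w_{D,a}}(\zeta)|^2$ over the $\zeta$ whose denominator is rough, prime to $D$ and at most $Q$ does not exceed $(D^\eta Q^{2\kappa})^2$.*

For $Q\le P_0$ only $\zeta=0$ occurs, and the claim is clear. We induct on $\lfloor\log_2Q\rfloor$. Let $U$ be the trigonometric polynomial with the coefficients in question. Viewed on a product space indexed by primes, it has degree at most $k=\lfloor\log Q/\log P_0\rfloor$.

Let $r$ be the least even integer that is at least $4L/(\kappa\log Q)$. Then $16r\le L$, so $(16r)^k\le Q^\kappa$. Also $DQ^r\le H^5$. Hölder's inequality and (2.1), applied to $D^d\mathbf 1_{a+D\mathbb Z^d}|U|^r$, give
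$$\|U\|_2^2=\mathbb E_Iw_{D,a}\overline U\le D^\eta(2e^{3L})^{1/r}\|U\|_r\le D^\eta Q^\kappa\|U\|_r .$$

Let $\mathcal P$ be a nonempty set of primes. Split the frequencies of $L_{\mathcal P}U$ according to the $\mathcal P$-part $q>1$ of their denominator. There are at most $2^k$ values of $q$. By Möbius inversion, $\sum_{\operatorname{den}\zeta=q}e(\zeta\cdot y)$ is a sum of at most $2^k$ terms $\pm n^d\mathbf 1_{n\mathbb Z^d}(y)$ with $n\mid q$.

Thus $L_{\mathcal P}U(x_{\mathcal P},\cdot)$ is a signed sum of at most $4^k$ polynomials whose coefficients are among those in the claim for $(Dn,Q/q)$. Each has norm at most $(Dn)^\eta(Q/q)^{2\kappa}\le D^\eta Q^{2\kappa}$. Lemma 2.6 now gives
$$\|U\|_2^2\le D^\eta Q^{2\kappa}\max\big(\|U\|_2,\,D^\eta Q^{2\kappa}\big),$$
which proves the claim.

Write $\operatorname{den}\zeta=q_1q_2$ with $q_1$ smooth and $q_2$ rough. Fix $q_1$ and a dyadic range $Q/2<q_2\le Q$. By Parseval's identity modulo $q_1$ and the claim with $D=q_1$, the sum of $|\widehat w(\zeta)|^2$ over these $\zeta$ is at most $q_1^{2\eta}Q^{4\kappa}$. Since $\Gamma(q_2)\le q_2^{-1/(4d)}$, the sum over $Q$ converges. What remains is
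$$\sum_{q_1\text{ smooth}}\Gamma(q_1)q_1^{3\eta}\le\prod_{p\le P_0}\big(1+Cp^{9d\eta-1}\big)\le\exp\big(CP_0^{9d\eta}\big)=\exp(CL^{0.0036}).\qquad∎$$

We now fix some parameters. Given an integer $H$, put $R_0=H^{6(d+2)}$. Let $k_0$ be the least index with $N_{k_0}\ge(HR_0)^{1/\delta}$, and let $R=\lceil N_{k_0}^d\rceil$. Thus $R\le H^C$.

For $q\le H$ let $\Xi_q=\{\xi:\operatorname{den}(q\xi)\le H\}$, and let $F^q$ be the lift of $f$ with frequencies $\Xi_q$ and window $qR_0$. Summing first over the $\xi$ with $q\xi=\zeta$, we find for $y\in\mathbb Z^d$ that
$$F^q(u,y+qz)=\sum_{\operatorname{den}\zeta\le H}e(\zeta\cdot z)\,\mathbb E_{z'}f(y+qz')e(-\zeta\cdot z'),\tag{2.6}$$
where $z'$ runs over the cube of side $R_0$ on which $y+qz'\in u+[qR_0]^d$. By (2.1) and duality, the squares of these coefficients sum to at most $2\,\mathbb E_{z'}|f(y+qz')|^2$.

**Corollary 2.8.** *There is a universal $C_1$ with the following property. Let $L$ be large and $H\ge e^{C_1L}$. Let $E'$ have density at least $e^{-L}/2$ in a cube of side $R$. Then there are $q\le e^{3L/\eta}$, $a\in[q]^d$ and a probability measure $\omega$ on $E'$ such that:*

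(a) *If $U$ is real with frequencies in $\Xi_q$, then $\int|SU|\,d\omega\le\exp(L^{1/100})\|U\|_*$, where*
$$\|U\|_*^2=\mathbb E_{b\in[q]}\sum_\zeta(\operatorname{den}\zeta)^{-\eta}|\widehat{U_b}(\zeta)|^2,\qquad U_b(z)=U(a+\gamma(b)+qz).$$

(b) *If $\varphi\ge0$, and every function $\varphi(y+q\,\cdot)$ has mean square at most $\varepsilon^2$ on every cube of side $R_0$, then $\int A_{k_0}\varphi\,d\omega\le3\exp(L^{1/100})\,\varepsilon$.*

*Proof.* The set $E'$ has density at least $e^{-2L}$ in at least $e^{-2L}R^d$ of the cubes $I=u+[R_0]^d$. For each such cube choose $q\le H^3$ and $a\in[q]^d$ maximizing
$$q^{d-\eta}\,|E'\cap I\cap(a+q\mathbb Z^d)|/|I| .$$
The maximum lies between $e^{-2L}$ and $2q^{-\eta}$, so $q\le e^{3L/\eta}\le H$. At least $e^{-CL}R^d$ of the cubes share the same $(q,a)$. For these, let $\omega_u$ be uniform on $E'\cap I\cap(a+q\mathbb Z^d)$, and let $\omega$ be the average of the $\omega_u$.

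Write $x=a+qx'$. By maximality, the density of $\omega_u$ in the variable $x'$, multiplied by the sign of $SU$, is a function $w$ as in Lemma 2.7. Moreover,
$$SU(a+qx')=\mathbb E_b\sum_\zeta\widehat{U_b}(\zeta)\,G_{q,b}(\zeta)\,e(\zeta\cdot x').$$
Cauchy–Schwarz and Lemmas 2.1 and 2.7 give (a) for each $\omega_u$, hence for $\omega$.

For (b) we may restrict $\varphi$ to a cube of side $O(R)$, so that $\|\varphi\|_{\ell^2}^2\lesssim\varepsilon^2R^d$. Let $F^q$ now be the lift of $\varphi$. Under the joint law of $u$ and $x\sim\omega_u$, each pair has probability at most $e^{CL}(RR_0)^{-d}$. Apply Lemma 2.2, with $HR_0$ in place of $R$, for each value of $x-u$. It shows that replacing $A_{k_0}\varphi(x)$ by $SV_{k_0}F^q(u,x)$ costs $\lesssim_\lambda e^{CL}H^{-\delta}\varepsilon$ in mean. This is at most $\varepsilon$ if $C_1$ is big enough. By (2.6), $\|V_{k_0}F^q(u,\cdot)\|_*\le\sqrt2\,\varepsilon$. Now apply (a) to each $\omega_u$. ∎

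## 3. Fluctuations of Polynomial Averages of Bounded Functions

The theorem in the introduction is the case $\lambda=\beta-\alpha$ of the following.

**Theorem 3.1.** *Let $T_i$, $P_i$ and $f:X\to[0,1]$ be as in the introduction, and let $0<\lambda\le1$. Then for all $K\ge1$*
$$\mu\Big(\Big\{x:J_\lambda\Big(\big(\mathbb E_{n\le N}f(T_1^{P_1(n)}\cdots T_l^{P_l(n)}x)\big)_{N\ge1}\Big)\ge K\Big\}\Big)\le c_1e^{-c\lambda^2K},$$
*where $c>0$ is universal and $c_1$ depends only on $d$ and $\lambda$.*

**Remark 3.2.** Exponential decay is best possible for every nonconstant $P$ and all $0<\alpha<\beta<1$. Take $\theta$ big in terms of $P,\alpha,\beta$, and rotate a cyclic group of order $2\max_{n\le\theta^{K+3}}|P(n)|+1$. Let $f(P(n))$ be the parity of $j$ when $\theta^j<n\le\theta^{j+1}$, $1\le j\le K+2$. This is consistent because $P$ is eventually injective. The averages at $0$ fluctuate at least $K$ times, and this point has measure at least $\theta^{-CK}$.

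**Remark 3.3.** Unlike the theorems of [KW, Mo], Theorem 3.1 has no analogue for all nonnegative functions. By [BM], there is an integrable $f\ge0$ whose averages along the squares diverge on a set of positive measure. Their lower limit is finite by Fatou's lemma, so with positive probability they cross some fixed gap infinitely often.

We turn to the proof. By Lemma 2.4 we may fix a periodic $f:\mathbb Z^d\to[0,1]$. The main step is the following.

**Proposition 3.4.** *There are universal $C_2,C_3\ge1$ such that the following holds for large $L$. Let $M\ge L^{1/100}$ be an integer, $\Lambda=\min(M,L)$ and $K=\lceil C_3L/\lambda^2\rceil$. Let $\mathcal K$ be an interval of at most $e^\Lambda$ indices, all satisfying*
$$N_k\ge\exp\big(C_2(L+M^{66})\big),$$
*partitioned into intervals called blocks. Let $E$ be the set of $x$ for which $(A_kf(x))_{k\in\mathcal K}$ has $K$ successive $\lambda$-jumps, each inside a block, with at most $M$ in any block. Then $E$ has density at most $e^{-L}$.*

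*Proof.* Suppose not. Put
$$Y=M^6,\qquad H=\lceil\exp(C_1L+Y^{11})\rceil,\qquad\lambda'=\lambda/(10C_0).$$
Let $\Omega,R_0,k_0,R$ be as in Section 2. Choose $C_2$ so that $N_k\ge R^{1/\delta}$ on $\mathcal K$.

**Step 1: bounded models.** Let $q\le e^{3L/\eta}$, $y\in[q]^d$ and $u\in\mathbb Z^d$. Push the cube and the function $f(y+q\,\cdot)$ in (2.6) forward to $\Omega$. Apply Theorem 2.5 with $\nu'$ uniform, and truncate the result at $\pm C_0$. We obtain
$$\Phi_{q,y}(u,\cdot):\Omega\to[-C_0,C_0],$$
periodic in $u$. Its Fourier coefficients with denominator at most $e^Y$ differ from those of $F^q(u,y+q\,\cdot)$ by at most $e^{-Y}$ in $\ell^2$. Both properties are preserved by $V_k$.

**Step 2: choice of a cube.** Apply Lemma 2.3 to $u\mapsto(\Phi_{q,y}(u,z)+C_0)/(2C_0)$ for each $z$. There are only $e^{O(L)}$ pairs $(q,y)$. By Markov's inequality there is a universal $C_4\ge6C_0$ such that, for $u$ outside a set of density $e^{-3L}$,
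$$\mathbb P_{z\in\Omega}\Big(\Psi_{\lambda'}\big(V_\bullet\Phi_{q,y}(u,z)\big)>C_4L/\lambda\Big)\le e^{-30L}\quad\text{for all }q,y.\tag{3.1}$$
By Lemma 2.2, after enlarging $C_1$, all but a proportion $e^{-3L}$ of the pairs $(u,x)$ with $x\in u+[R]^d$ satisfy
$$|A_kf(x)-SV_kF^q(u,x)|\le\lambda/10\quad\text{for all }q\text{ and all }k\in\mathcal K.\tag{3.2}$$
We can therefore fix $u$ satisfying (3.1) such that the set $E'$ of $x\in E\cap(u+[R]^d)$ satisfying (3.2) has density at least $e^{-L}/2$ in that cube. Let $q,a,\omega$ be given by Corollary 2.8, and write $\Phi_{y,k}(z)=V_k\Phi_{q,y}(u,z)$.

**Step 3: choice of blocks.** Select the blocks independently with probability $\vartheta=\min(1,M^3/L)$. Put $t=\lceil\vartheta K/2\rceil\le M^4$. A **pattern** $\pi$ consists of $t$ successive pairs $k_i<k_i'$ with signs. Each pair must lie inside a selected block, with at most $M$ pairs in any block. Put
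$$\ell_\pi\big((s_k)_k\big)=\frac1t\sum_{i=1}^t\pm(s_{k_i'}-s_{k_i}).$$
There are at most $(2|\mathcal K|^2)^t\le e^{Y/2}$ patterns.

For $x\in E'$, the number of its $K$ jumps that are selected has mean $\vartheta K$ and variance at most $\vartheta(1-\vartheta)KM$. So it is at least $t$ with probability at least $9/10$. In that case (3.2) gives
$$\max_\pi\big|\ell_\pi\big(SV_\bullet F^q(u,x)\big)\big|\ge\tfrac45\lambda .\tag{3.3}$$

Let $Z_y\subset\Omega$ be the set of $z$ for which
$$\sum_{\text{selected blocks }\mathcal J}\min\Big(2C_0M,\ \Psi_{\lambda'}\big((\Phi_{y,k}(z))_{k\in\mathcal J}\big)\Big)>2\vartheta C_4L/\lambda .$$
If $z$ is outside the exceptional set in (3.1), the sum over all blocks is at most $C_4L/\lambda$. Such a $z$ never lies in $Z_y$ when $\vartheta=1$. When $\vartheta<1$, Chernoff's inequality shows that it lies in $Z_y$ with probability at most $\exp(-\vartheta C_4L/(6\lambda C_0M))\le e^{-M^2}$.

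Let $y(b)\in[q]^d$ be congruent to $a+\gamma(b)$ modulo $q$. By Markov's inequality we can fix a selection for which (3.3) holds on a set of $\omega$-measure at least $1/2$, and
$$\mathbb E_{b\in[q]}\,\mathbb P(Z_{y(b)})\le2(e^{-30L}+e^{-M^2})\le e^{-25\Lambda}.\tag{3.4}$$
For $z\notin Z_y$ and every pattern,
$$|\ell_\pi(\Phi_{y,\bullet}(z))|\le\lambda'+\frac{2\vartheta C_4L}{\lambda t}\le\lambda'+\frac{4C_4\lambda}{C_3}\le2\lambda',\tag{3.5}$$
where we have chosen $C_3=40C_0C_4$.

**Step 4: return to the integers.** With $\nu$ uniform on $\Omega$, define $U_k$ on $\mathbb Z^d$ by
$$U_k(y+qz)=W_\nu\big(\Phi_{y,k}\mathbf 1_{\Omega\setminus Z_y}\big)(z)\qquad(y\in[q]^d).$$
Its frequencies lie in $\Xi_q$. We estimate the denominators up to $e^Y$ by Step 1 and (3.4). For the larger ones we use the weight in $\|\cdot\|_*$, as the coefficients of both functions are $O(1)$ in $\ell^2$. This gives
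$$\|V_kF^q(u,\cdot)-U_k\|_*\le e^{-Y}+C_0e^{-12\Lambda}+Ce^{-\eta Y/2}\le e^{-10\Lambda}.$$

The frequencies of $U_k$ have denominator at most $H^2$, and its coefficients have $\ell^1$ norm $O(H^{d+1})$. Hence $\|SU_k-A_{k_0}U_k\|_\infty\lesssim H^{d+3}/N_{k_0}\le1/H$. Together with Corollary 2.8(a), this yields
$$\sum_{k\in\mathcal K}\int|SV_kF^q(u,x)-A_{k_0}U_k(x)|\,d\omega(x)\le e^{-7\Lambda}.\tag{3.6}$$

Now put
$$\varphi=\sum_\pi\big(|\ell_\pi(U_\bullet)|-2C_0\lambda'\big)_+ .$$
Apply Theorem 2.5 once for each pattern, using (3.5) and taking for $\nu'$ any cube of side $R_0$. It shows that $\varphi$ satisfies the hypothesis of Corollary 2.8(b) with $\varepsilon=e^{-Y/2}$. Since $A_{k_0}$ is an averaging operator,
$$\int\max_\pi|\ell_\pi(A_{k_0}U_\bullet)|\,d\omega\le2C_0\lambda'+\int A_{k_0}\varphi\,d\omega\le\frac\lambda5+3e^{\Lambda-Y/2}.$$
By (3.3) and (3.6), the left-hand side is at least $\frac25\lambda-2e^{-7\Lambda}$. This is a contradiction for large $L$. ∎

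*Proof of Theorem 3.1.* It suffices to show, for every large $L$, that the number of $2\lambda$-jumps of $(\mathbb E_{n\le N}f(x+\gamma(n)))_N$ is $O(L/\lambda^2)$ outside a set of density $O(e^{-L})$. Put $H=\lceil e^{L/\delta}\rceil$ and $Q=\operatorname{lcm}(1,\dots,H)\le3^H$. We split the scales into four ranges, losing at most one jump at each division.

**Short averages.** Consecutive averages differ by at most $1/N$. So the range $N\le e^{3C_2L}$ contains $O(L/\lambda)$ jumps. Beyond it, rounding $N$ down to the nearest $N_k$ changes the average by at most $\lambda/4$. It remains to count the $\lambda$-jumps of $(A_kf(x))_k$ with $N_k\ge e^{2C_2L}$.

**The range $e^{2C_2L}\le N_k<\exp(L^{67})$.** Let $M=\lceil L^{1/100}\rceil$, so that $M^{66}\le L$. This range contains at most $L^{68}\le M^{6800}$ indices. For $0\le j\le6800$, cut it into blocks of length $M^j$, the partitions being nested.

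Assign to each jump the least $j$ for which it lies inside one block. A block of length $M^j$ contains at most $M$ jumps assigned to $j$, because each crosses a different boundary between its sub-blocks. Apply Proposition 3.4 to each of the partitions with $j\ge1$. Outside a set of density $6800e^{-L}$, there are $O(L/\lambda^2)$ jumps.

**The range $\exp(L^{67})\le N_k<Q^{1/\delta}$.** This range contains at most $e^{L'}$ indices, where $L'=2L/\delta$. Apply Proposition 3.4 with $L'$ in place of $L$, with a single block, and with $M=K=\lceil C_3L'/\lambda^2\rceil$. This is allowed because $C_2(L'+M^{66})\le L^{67}$ for large $L$.

**The range $N_k\ge Q^{1/\delta}$.** Let $F$ be the lift with frequencies $Q^{-1}\mathbb Z^d/\mathbb Z^d$ and window $Q$. Then $F(u,v)$ is the value of $f$ at the point of $u+[Q]^d$ that is congruent to $v$ modulo $Q$. In particular $0\le F\le1$.

Take $u$ uniform over a common period and $x$ uniform in $u+[Q]^d$. By Lemma 2.2, with probability at least $1-e^{-L}$ we have $|A_kf(x)-SV_kF(u,x)|\le\lambda/10$ throughout the range. In that case the number of $\lambda$-jumps is at most $\frac4\lambda\Psi_{\lambda/2}(SV_\bullet F(u,x))$.

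Here $x\bmod Q$ is independent of $u$, and $S$ is an averaging operator. By convexity and Lemma 2.3,
$$\mathbb E\exp\big(c\lambda\,\Psi_{\lambda/2}(SV_\bullet F(u,x))\big)\le\max_v\,\mathbb E_u\exp\big(c\lambda\,\Psi_{\lambda/2}(V_\bullet F(u,v))\big)\lesssim1 .$$
So this range also contains $O(L/\lambda^2)$ jumps outside a set of density $O(e^{-L})$.

Finally, take $L$ to be a small universal multiple of $\lambda^2K$, and choose $c_1$ to cover the values of $K$ for which $L$ is not yet large. ∎

## References

[BM] Z. Buczolich, R. D. Mauldin, Divergent square averages, *Ann. of Math.* 171 (2010).

[Bo] J. Bourgain, Pointwise ergodic theorems for arithmetic sets, *Publ. Math. IHÉS* 69 (1989).

[Ga] U. Gabor, Fluctuations of ergodic averages for amenable group actions, arXiv:1902.07912.

[GS] B. Green, M. Sawhney, New bounds for the Furstenberg–Sárközy theorem, preprint (2024).

[GT] B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, *Ann. of Math.* 175 (2012).

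[HL] G. Hong, W. Liu, Quantitative ergodic theorems for actions of groups of polynomial growth, arXiv:2104.02635.

[IMMS] A. D. Ionescu, Á. Magyar, M. Mirek, T. Z. Szarek, Polynomial averages and pointwise ergodic theorems on nilpotent groups, *Invent. Math.* 231 (2023).

[Iv] V. V. Ivanov, Geometric properties of monotone functions and probabilities of random fluctuations, *Siberian Math. J.* 37 (1996).

[IW] A. D. Ionescu, S. Wainger, $L^p$ boundedness of discrete singular Radon transforms, *J. Amer. Math. Soc.* 19 (2006).

[JSW] R. L. Jones, A. Seeger, J. Wright, Strong variational and jump inequalities in harmonic analysis, *Trans. Amer. Math. Soc.* 360 (2008).

[KLLM] P. Keevash, N. Lifshitz, E. Long, D. Minzer, Hypercontractivity for global functions and sharp thresholds, *J. Amer. Math. Soc.* 37 (2024).

[KMT] B. Krause, M. Mirek, T. Tao, Pointwise ergodic theorems for non-conventional bilinear polynomial averages, *Ann. of Math.* 195 (2022).

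[KW] S. Kalikow, B. Weiss, Fluctuations of ergodic averages, *Illinois J. Math.* 43 (1999).

[Mo] N. Moriakov, Fluctuations of ergodic averages for actions of groups of polynomial growth, arXiv preprint (2016).

[MSZ1] M. Mirek, E. M. Stein, P. Zorin-Kranich, A bootstrapping approach to jump inequalities and their applications, *Anal. PDE* 13 (2020).

[MSZ2] M. Mirek, E. M. Stein, P. Zorin-Kranich, Jump inequalities for translation-invariant operators of Radon type on $\mathbb Z^d$, *Adv. Math.* 365 (2020).

[So] H. Song, Pointwise ergodic theorems on nilpotent groups of arbitrary step, arXiv:2612.34171.
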